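\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{Lemma}[Theo]{Lemma}
\newtheorem{Cor}[Theo]{Corollary}
\theoremstyle{definition}
\newtheorem{Exm}[Theo]{Example}
\newtheorem{Assum}{Assumption}
\numberwithin{equation}{section}

\begin{document}

\title{The principal Dirichlet eigenfunction and the heat kernel\\ of an arbitrary convex domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove two-sided estimates for the Dirichlet heat kernel of every convex domain $U\subseteq\R^n$, bounded or not, for all times and with constants depending only on $n$. They have the form known for inner uniform domains, except that points are first moved along the gradient flow of the logarithm of the ground state. Without this motion the estimates are false. In the plane we also determine the ground state $\varphi_U$, up to absolute constants, at every point of every bounded convex domain. In conformal strip coordinates it is comparable to a cosine times the ground state of an ordinary differential equation. This answers a question of Chao and Saloff-Coste for all bounded planar convex domains. Finally, we compare $\varphi_U$ with the ground state of an arbitrary perturbation of $U$, with explicit constants that are free of the dimension.
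\end{abstract}

{\small {\it AMS 2020 subject classifications}: Primary 35K08, 35J05, 60J60; Secondary 30C20, 35P15}

\tableofcontents

\section{Introduction}

Let $U\subseteq\R^n$ be a bounded domain. Write $p^D_U$ for its Dirichlet heat kernel, $\lambda_U$ for its first Dirichlet eigenvalue, and $\varphi_U$ for the positive eigenfunction with $L^2$-norm one. Suppose $U$ is inner uniform. Lierl and Saloff-Coste \cite{LS}, building on \cite{GS}, proved that $e^{\lambda_Ut}p^D_U(t,x,y)/\varphi_U(x)\varphi_U(y)$ lies between two expressions of the form
\begin{equation}\label{gauss}
\frac{c_1}{\sqrt{\mu(B(x,\sqrt t))\,\mu(B(y,\sqrt t))}}\exp\Big(-\frac{d(x,y)^2}{c_2t}\Big),
\end{equation}
where $d\mu=\varphi_U^2\,dx$ and $d$ is the inner metric. The constants depend on those of inner uniformity.

Two problems remain. The first is to replace (\ref{gauss}) when inner uniformity fails or degenerates; see \cite{CS2} for thin annular domains. The second was posed by Chao and Saloff-Coste \cite[Section 6.2]{CS}. It is to find a \emph{caricature function}, that is, an explicit function comparable to $\varphi_U$ uniformly over a family of domains. They found one for several uniformly inner uniform families, including regular polygons and triangles whose angles are bounded below.

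This paper treats both problems for convex domains, with no hypothesis on eccentricity or smoothness. The Neumann heat kernel of a convex domain satisfies Gaussian bounds with constants depending only on $n$ \cite{LY}. The Dirichlet case is different. The constants in (\ref{gauss}) degenerate in thin sectors, and (\ref{gauss}) fails outright inside a parabola (Examples \ref{sector} and \ref{parabola}). The reason is that conditioned Brownian motion is pushed out of a thin region much faster than it diffuses. Our first theorem accounts for this motion.

A \emph{profile} of a convex domain $U$ is a positive log-concave solution of $-\Delta h=\lambda h$ that tends to $0$ at every point of $\partial U$. If $U$ is bounded, then $\varphi_U$ is a profile \cite{BL}. Every unbounded convex domain has a profile for which $\lambda$ is the bottom $\lambda_U$ of the spectrum (Lemma \ref{exist}).

\begin{Theo}\label{main}
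Let $U\subseteq\R^n$ be any convex domain and let $h$ be a profile with eigenvalue $\lambda$. Let $\Phi$ be a log-concave function on $U$ with $K^{-1}\Phi\le h\le K\Phi$, for instance $\Phi=h$. For $x\in U$ define $x_t$ and $\V$ by
\[
\dot x_t=\nabla\log\Phi^2(x_t),\quad x_0=x,\qquad \V(x,t)=\int_{U\cap B(x_t,\sqrt t)}\Phi^2\,dz .
\]
Then for all $t>0$ and $x,y\in U$,
\[
\frac{c\,e^{-C|x_{t/5}-y_{t/5}|^2/t}}{\sqrt{\V(x,t/2)\V(y,t/2)}}
\le\frac{e^{\lambda t}p^D_U(t,x,y)}{\Phi(x)\Phi(y)}\le
\frac{C\,e^{-c|x_{t/5}-y_{t/5}|^2/t}}{\sqrt{\V(x,t/5)\V(y,t/5)}} .
\]
The constants $c,C>0$ depend only on $n$ and $K$.
\end{Theo}

Section \ref{flow} defines the flow when $\Phi$ is not differentiable. The two bounds differ by the constant in the exponent, as in (\ref{gauss}), and by a bounded change of time in $\V$. The same estimate holds for the Langevin diffusion of every smooth convex potential on $\R^n$ (Theorem \ref{general}), and in that generality the change of time cannot be avoided (Example \ref{times}).

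Theorem \ref{main} accepts any log-concave caricature function as input. Our second theorem supplies one in the plane. Let $S=\{s+i\sigma:|\sigma|<\pi/2\}$.

\begin{Theo}\label{planar}
Let $U\subseteq\mathbb C$ be any bounded convex domain. Let $F:S\to U$ be a conformal map sending $\pm\infty$ to the endpoints of a diameter, and put $m(s)=|F'(s)|^2$ for real $s$. Let $\psi>0$ be the ground state in $H^1(\R)$ of
\begin{equation}\label{string}
-\psi''+\psi=\Lambda m\psi,\qquad \int_\R\psi^2m\,ds=1 .
\end{equation}
Then, on all of $S$ and with absolute implied constants,
\[
\varphi_U(F(s+i\sigma))\asymp\psi(s)\cos\sigma .
\]
\end{Theo}

Since $\varphi_U$ is log-concave, the least log-concave majorant of any function comparable to $\varphi_U$ is again comparable to $\varphi_U$. This gives the following.

\begin{Cor}\label{cor}
For every bounded convex $U\subseteq\R^2$, the estimate of Theorem \ref{main} holds with absolute constants, with $\lambda=\lambda_U$, and with $\Phi$ the least log-concave majorant of $(\psi\cos\sigma)\circ F^{-1}$.
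\end{Cor}

Thus the eigenvalue, the Riemann map and one ordinary differential equation determine the heat kernel estimate. For $n\ge3$ we do not obtain a caricature function. There Theorem \ref{main}, like (\ref{gauss}), expresses the heat kernel through the profile.

The last theorem concerns perturbations. For the Laplacian, it removes the bounded eccentricity hypothesis from \cite[Theorem 2.1]{CS} and makes the constants explicit.

\begin{Theo}\label{perturb}
Let $V\subseteq\R^n$ be a bounded convex domain of diameter $D$, and let $U$ be any bounded domain.
\begin{enumerate}
\item If $U\subseteq V$, then $\varphi_U\le e^{D\sqrt{\lambda_U-\lambda_V}}\varphi_V$ on $U$.
\item If $U\supseteq V$, then $\varphi_U\ge e^{-2D\sqrt{\lambda_V-\lambda_U}}\big(\int_V\varphi_U\varphi_V\big)\varphi_V$ on $V$.
\item If $V\subseteq U\subseteq cV$ and $\eta=D\sqrt{\lambda_V(c^2-1)}$, then
\[
\varphi_U\ge\Big(1-\frac{2\eta^2}{3\pi^2}\Big)e^{-2\eta}\varphi_V\ \text{ on }V,\qquad \varphi_U\le e^{\eta}\varphi_{cV}\ \text{ on }U.
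\]
\end{enumerate}
\end{Theo}

We now describe the closest earlier work and the tools that we borrow.

First, two-sided Dirichlet heat kernel bounds are known in $C^{1,1}$ and Lipschitz domains \cite{Zh,Va}, with constants that depend on the domain. Serafin \cite{Se} obtained short-time bounds with the exact Gaussian factor in convex $C^{1,1}$ domains. Lu and Tuerkoen \cite{LT} recently proved that $\varphi_U^p$ is concave for $p$ of order $(\lambda_U\operatorname{diam}(U)^2)^{-1}$. Their exponent, necessarily, degenerates in thin sectors.

Second, we use Wang's dimension-free Harnack inequality \cite{Wa}. It is known to give Gaussian upper bounds with balls centered at $x$ and $y$ \cite{GW,Ta}, and we adapt that argument. Those bounds have no matching lower bound in general. Two-sided bounds centered on a deterministic flow appear in \cite{DM,MPZ}, for drifts of at most linear growth and bounded times. Our drift blows up at the boundary, and only convexity is available to control it.

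Third, Jerison \cite{Je} and Grieser and Jerison \cite{GJ} showed that an ordinary differential equation governs the ground state of a long planar convex domain; see \cite{Be} for higher dimensions. Their approximation has an additive error, so it says little where $\varphi_U$ is small. Theorem \ref{planar} is multiplicative and covers the exponentially small tails, the tips and the corners. One step of its proof uses Carleman's differential inequality for cross-sectional norms.

Section \ref{examples} contains examples and Section \ref{prelim} the preliminaries. Theorems \ref{main} and \ref{perturb} are proved in Section \ref{proofs}, and Theorem \ref{planar} in Section \ref{plane}, which can be read on its own. The Appendix adapts two known arguments to our setting.

\section{Examples}\label{examples}

\begin{Exm}\label{sector}
Suppose a convex domain satisfies the bounds (\ref{gauss}). Then $\mu$ is doubling \cite{SC}, and with probability at least $3/4$ the Doob-transformed process is within $C\sqrt t$ of its starting point $x$ at time $t$. By Lemma \ref{tube} it is also within $C\sqrt t$ of $x_t$ with probability at least $3/4$. Hence $|x_t-x|\lesssim\sqrt t$, and Theorem \ref{main} reduces to (\ref{gauss}).

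In a circular sector with vertex $0$ and angle $\alpha$, however, the ratio $\mu(B(0,2r))/\mu(B(0,r))$ tends to $2^{2+2\pi/\alpha}$ as $r\to0$. So the constants in (\ref{gauss}) cannot be uniform in $\alpha$.
\end{Exm}

\begin{Exm}\label{parabola}
Let $U=\{z\in\mathbb C:\re z>(\operatorname{Im}z)^2\}$, for which $\lambda_U=0$. The function $\cosh(\pi\sqrt{z-1/4})$ maps $U$ conformally onto the right half-plane. So the harmonic profile is its real part, up to a factor, and Theorem \ref{main} is explicit for all times.

For a fixed $x$ on the axis, $\dot x_t\sim\pi x_t^{-1/2}$ as $t\to\infty$. Thus $x_t\asymp t^{2/3}$ and $\log\V(x,t)\asymp t^{1/3}$, which gives $-\log p^D_U(t,x,x)\asymp t^{1/3}$. This agrees with the exit time estimate of \cite{BDS}. Balls centered at $x$ would give the wrong order $t^{1/4}$.
\end{Exm}

\begin{Exm}
Let $U$ be a convex polygon with interior angles $\alpha_\pm$ at $F(\pm\infty)$. Let its other vertices have exterior angles $\kappa_j$ and preimages with real parts $r_j$. By (\ref{SC}) below,
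\[
m(s)=\mathrm{const}\cdot e^{(\alpha_--\alpha_+)s/\pi}\prod_j\cosh(s-r_j)^{-\kappa_j/\pi}.
\]
Theorem \ref{planar} is uniform in the angles, the side lengths and the number of sides. For a triangle there is a single factor, with $r_1=0$ and $\kappa_1=\alpha_-+\alpha_+$. So the lower bound on the angles in \cite[Theorem 2.4]{CS} is not needed for this caricature.
\end{Exm}

\begin{Exm}\label{times}
We test Theorem \ref{general} on $\R$. For $W(x)=ax$ we have $k(t,0,0)=(4\pi t)^{-1/2}e^{-a^2t/4}$ and $\V(0,\theta t)\ge\sqrt{\theta t}\,e^{a^2\theta t}$. So the time $t/5$ in the upper bound cannot be replaced by $\theta t$ with $\theta>1/4$.

For $W(x)=x^2/2$, as $x\to\infty$, Mehler's formula gives $\log k(t,x,x)\sim x^2/(1+e^t)$, while $-\log\V(x,\theta t)\sim x^2e^{-2\theta t}/2$. Taking $t$ large shows that the time $t/2$ in the lower bound cannot be replaced by $\theta t$ with $\theta<1/2$.
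\end{Exm}

\begin{Exm}
Let $V=(-N,N)\times(-\frac12,\frac12)$ and $U=V\cup\big((0,N)\times(-\frac c2,\frac c2)\big)$, where $N\ge1$ and $1<c\le2$. Then $\lambda_U\le\pi^2c^{-2}+\pi^2N^{-2}$. The Poincar\'e inequality on vertical segments now shows that $\varphi_U^2$ has mass at most $N^{-2}(1-c^{-2})^{-1}\asymp\eta^{-2}$ in the left half of $V$. Hence some bound on $\eta$ is necessary for the lower estimate in Theorem \ref{perturb}(3).
\end{Exm}

\section{Preliminaries}\label{prelim}

\subsection{Notation}
The letters $c,C$ denote positive constants that may change from line to line. In Sections \ref{prelim} and \ref{proofs} they depend only on $n$ and the number $M$ of Section \ref{flow}. In Section \ref{plane} they are absolute. We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ for $A\lesssim B\lesssim A$.

\subsection{The diffusion of a convex potential}

\begin{Assum}\label{ass}
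$U\subseteq\R^n$ is a convex domain, and $W$ is a smooth convex function on $U$ that tends to $+\infty$ at every point of $\partial U$. From every starting point, the solution of $dX_t=\sqrt2\,dB_t-\nabla W(X_t)\,dt$ stays in $U$ for all time.
\end{Assum}

Put $d\mu=e^{-W}dx$ on $U$ and $\mathcal L=\Delta-\nabla W\cdot\nabla$. The semigroup $P_t$ of $X$ is the minimal heat semigroup of $\mathcal L$. It has a smooth, positive, symmetric kernel $k(t,x,y)$ with respect to $\mu$.

\begin{Lemma}\label{doob}
Assumption \ref{ass} holds for every smooth convex $W$ on $\R^n$. It also holds for $W=-2\log h$ when $h$ is a profile of $U$, and then $k(t,x,y)=e^{\lambda t}p^D_U(t,x,y)/h(x)h(y)$.
\end{Lemma}

\begin{proof}
Fix $o\in U$. Since $\nabla W$ is monotone, $\mathcal L|x-o|^2\le2n+2|x-o||\nabla W(o)|$. For a profile we have $\mathcal Lf=h^{-1}(\Delta+\lambda)(hf)$, which gives the formula for $k$ and also $\mathcal L(1/h)=\lambda/h$. So $\Psi=1+|x-o|^2$ in the first case, and $\Psi=1+|x-o|^2+1/h$ in the second, has compact sublevel sets in $U$ and satisfies $\mathcal L\Psi\le\mathrm{const}\cdot\Psi$. This excludes explosion.
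\end{proof}

We need two standard inequalities. The first is Wang's Harnack inequality: for $f\ge0$, $p>1$ and $x,y\in U$,
\begin{equation}\label{wang}
(P_tf(y))^p\le\exp\Big(\frac p{p-1}\frac{|x-y|^2}{4t}\Big)P_t(f^p)(x).
\end{equation}
Because our drift is singular, a proof is included in Section \ref{appwang}. The second is Davies' inequality, which holds on every weighted manifold by the integrated maximum principle \cite[Chapter 12]{Gr}: for $v\in\R^n$,
\begin{equation}\label{davies}
\|e^{v\cdot z}P_tf\|_{L^2(\mu)}\le e^{|v|^2t}\|e^{v\cdot z}f\|_{L^2(\mu)} .
\end{equation}

\subsection{The gradient flow}\label{flow}

Let $\widehat W$ be a convex function on $U$ with $|W-\widehat W|\le M$. Extended by $+\infty$, it is lower semicontinuous on $\R^n$. For each $x\in U$ there is a unique locally Lipschitz curve $x_t$ with $x_0=x$ and $-\dot x_t\in\partial\widehat W(x_t)$ for almost every $t$ \cite[Chapter III]{Br}. It stays in $U$, and $(x_s)_t=x_{s+t}$. The next lemma says that $X$ follows this curve, however large $\nabla W$ may be.

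\begin{Lemma}\label{tube}
Let $N=n+2M$, $t>0$ and $x,z\in U$.
\begin{enumerate}
\item If $0<\alpha<1/(4t)$, then $\mathbb E^xe^{\alpha|X_t-x_t|^2}\le(1-4\alpha t)^{-N/2}$.
\item If $|z-x|\le\sqrt t$, then $\mathbb P^z(|X_t-x_t|<\sqrt t)\ge c$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Put $Z_s=X_s-x_s$ and $R_s=|Z_s|^2$. Convexity gives
\[
Z_s\cdot\nabla W(X_s)\ge W(X_s)-W(x_s),\qquad Z_s\cdot\dot x_s\ge\widehat W(x_s)-\widehat W(X_s),
\]
and the sum of the right-hand sides is at least $-2M$. By It\^o's formula, $R_s$ has drift at most $2N$ and quadratic variation $8R_s\,ds$. For any real $\alpha<1/(4t)$, the function
\[
H(s,R)=(1-4\alpha(t-s))^{-N/2}\exp\Big(\frac{\alpha R}{1-4\alpha(t-s)}\Big)
\]
solves $H_s+4RH_{RR}+2NH_R=0$. If $\alpha>0$, then $H(s,R_s)$ is a positive supermartingale, which proves (1). If $\alpha=-b/t<0$, it is a bounded submartingale. Since $R_0\le t$ in (2),
\[
\mathbb P^z(R_t<t)+e^{-b}\ge\mathbb E^ze^{-bR_t/t}\ge(1+4b)^{-N/2}e^{-1/4}.
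\]
Taking $b=b(N)$ large proves (2).
\end{proof}

\section{Proofs of main results}\label{proofs}

Theorem \ref{main} follows from Lemma \ref{doob} and the next theorem, applied with $W=-2\log h$, $\widehat W=-2\log\Phi$ and $M=2\log K$.

\begin{Theo}\label{general}
Suppose Assumption \ref{ass} holds. Let $x_t$ be the flow of Section \ref{flow}, and put $\V(x,t)=\mu(U\cap B(x_t,\sqrt t))$. Then for all $t>0$ and $x,y\in U$,
\[
\frac{c\,e^{-C|x_{t/5}-y_{t/5}|^2/t}}{\sqrt{\V(x,t/2)\V(y,t/2)}}\le k(t,x,y)\le\frac{C\,e^{-c|x_{t/5}-y_{t/5}|^2/t}}{\sqrt{\V(x,t/5)\V(y,t/5)}} .
\]
\end{Theo}

Throughout its proof, $a=x_{t/5}$, $b=y_{t/5}$ and $s=3t/10$, so that $t/5+s=t/2$.

\subsection{Upper bound for the heat kernel}

\begin{Lemma}\label{weighted}
For every $v\in\R^n$,
\[
\big\|k(t/2,x,z)\,e^{v\cdot(z-a)}\big\|_{L^2(d\mu(z))}\le Ce^{C|v|^2t}\,\V(x,t/5)^{-1/2}.
\]
\end{Lemma}

\begin{proof}
Let $f\ge0$ have $\|f\|_{L^2(\mu)}=1$, and put $g(z)=e^{v\cdot(z-a)}f(z)$. By duality it suffices to bound $P_{t/2}g(x)=\mathbb E^x[P_sg(X_{t/5})]$.

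Let $B=U\cap B(a,\sqrt{t/5})$. Apply (\ref{wang}) with $p=7/4$ and average over $B$. Since $1/(4(p-1)s)=10/(9t)$, we get
\[
P_sg(z)\le\exp\Big(\frac{10(|z-a|+\sqrt t)^2}{9t}\Big)\Big(\frac1{\mu(B)}\int_BP_s(g^{7/4})\,d\mu\Big)^{4/7}.
\]
The first factor is at most $C\exp(6|z-a|^2/(5t))$. Because $6/5<5/4$, Lemma \ref{tube}(1) at time $t/5$ shows that its expectation at $z=X_{t/5}$ is at most $C$.

For the second factor we use symmetry, H\"older's inequality with exponents $8/7$ and $8$, the bound $P_s\mathbf1_B\le1$, and (\ref{davies}):
\begin{align*}
\int_BP_s(g^{7/4})\,d\mu&=\int f^{7/4}e^{\frac74v\cdot(z-a)}P_s\mathbf1_B\,d\mu
\le\Big(\int e^{14v\cdot(z-a)}(P_s\mathbf1_B)^2\,d\mu\Big)^{1/8}\\
&\le\big(e^{98|v|^2s+14|v|\sqrt t}\mu(B)\big)^{1/8}.
\end{align*}
So the second factor is at most $Ce^{C|v|^2t}\mu(B)^{-1/2}$.
\end{proof}

Insert $1=e^{v\cdot(z-a)}e^{-v\cdot(z-b)}e^{v\cdot(a-b)}$ into $k(t,x,y)=\int k(t/2,x,z)k(t/2,y,z)\,d\mu(z)$. The Cauchy--Schwarz inequality and Lemma \ref{weighted} give
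\[
k(t,x,y)\le\frac{C^2e^{2C|v|^2t+v\cdot(a-b)}}{\sqrt{\V(x,t/5)\V(y,t/5)}} .
\]
The choice $v=(b-a)/(4Ct)$ yields the upper bound of Theorem \ref{general}.

\subsection{Lower bound for the heat kernel}

\begin{Lemma}\label{holder}
If $z,w\in U$, $r>0$ and $0<\mu(B)<\infty$, then
\[
k(2r,z,w)\ge\frac{\mathbb P^z(X_r\in B)^3}{\mu(B)}\,e^{-|z-w|^2/(2r)} .
\]
\end{Lemma}

\begin{proof}
Write $k_z=k(r,z,\cdot)$. Apply (\ref{wang}) with $p=2$ to $f=\min\{k_z/k_w,j\}$. Since $f^2k_w\le fk_z$, this gives $\int fk_z\,d\mu\le e^{|z-w|^2/(2r)}$. Letting $j\to\infty$, we get the same bound for $\int k_z^2/k_w\,d\mu$. By H\"older's inequality with three factors,
\[
\Big(\int_Bk_z\,d\mu\Big)^3\le\mu(B)\int k_zk_w\,d\mu\int\frac{k_z^2}{k_w}\,d\mu ,
\]
and $\int k_zk_w\,d\mu=k(2r,z,w)$.
\end{proof}

Let $X$ and $Y$ be independent copies of the diffusion, started at $x$ and $y$. Then $k(t,x,y)=\mathbb E\,k(2s,X_{t/5},Y_{t/5})$. By Lemma \ref{tube}(2), with probability at least $c$ the points $z=X_{t/5}$ and $w=Y_{t/5}$ satisfy $|z-a|<\sqrt{t/5}$ and $|w-b|<\sqrt{t/5}$.

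Let $B=U\cap B(x_{t/2},\sqrt{t/2})$. Since $a_s=x_{t/2}$ and $t/5\le s\le t/2$, Lemma \ref{tube}(2) also gives $\mathbb P^z(X_s\in B)\ge c$ for such $z$. Lemma \ref{holder} now yields
\[
k(t,x,y)\ge\frac{c\,e^{-C|a-b|^2/t}}{\V(x,t/2)} .
\]
Exchanging $x$ and $y$ and taking the geometric mean completes the proof of Theorem \ref{general}. \qed

\subsection{Comparison of principal eigenfunctions}

\begin{proof}[Proof of Theorem \ref{perturb}]
We follow the scheme of \cite[Section 4]{CS}, with (\ref{wang}) in place of intrinsic ultracontractivity. Take $h=\varphi_V$, so that $\mu$ is an invariant probability measure on $V$. Put $\delta=|\lambda_U-\lambda_V|$.

(1) The function $f=\varphi_U/\varphi_V$, extended by zero, has norm one in $L^2(\mu)$. Since $p^D_U\le p^D_V$, we have $f\le e^{\delta t}P_tf$. Averaging (\ref{wang}) with $p=2$ against $\mu$ gives $P_tf\le e^{D^2/(4t)}$. Now optimize in $t$.

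(2) Lemma \ref{holder} with $B=V$ gives $k(t,x,y)\ge e^{-D^2/t}$. Hence
\[
\varphi_U(x)\ge e^{\lambda_Ut}\int_Vp^D_V(t,x,y)\varphi_U(y)\,dy\ge e^{-\delta t-D^2/t}\varphi_V(x)\int_V\varphi_U\varphi_V .
\]
Again optimize in $t$.

(3) The eigenvalues $\lambda_U$ and $\lambda_V$ exceed $\lambda_{cV}=\lambda_V/c^2$ by at most $\eta^2/(cD)^2$. So (1), applied in $cV$, gives the upper bound. By \cite{AC}, the first two Dirichlet eigenvalues of $cV$ differ by at least $3\pi^2/(cD)^2$. Therefore each of $\varphi_U$ and $\varphi_V$ makes an angle $\vartheta$ with $\varphi_{cV}$ in $L^2$ for which $\sin^2\vartheta\le\eta^2/(3\pi^2)$. It follows that $\int\varphi_U\varphi_V\ge1-2\eta^2/(3\pi^2)$, and (2) gives the lower bound.
\end{proof}

\section{A caricature function for convex domains in $\R^2$}\label{plane}

This section proves Theorem \ref{planar}. We project $\varphi_U\circ F$ onto $\cos\sigma$. The projection solves (\ref{string}) up to an error controlled by the curvature of $\partial U$, and we show that this error changes the solution only by a bounded factor.

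Write $\varphi=\varphi_U$ and $\lambda=\lambda_U$. Place $U$ so that $F(-\infty)=0$ and $F(+\infty)=D=\operatorname{diam}U$.

\subsection{The conformal map}

The lines $\sigma=\pm\pi/2$ are mapped onto the upper and lower arcs of $\partial U$. Since $U\subseteq\{0<\re z<D\}$, the angle of the tangent along each arc is monotone, with values in $[-\pi/2,\pi/2]$. Let $\kappa_\pm(I)$ be the angle through which the tangent turns on $F(I\pm i\pi/2)$. Then $\kappa_\pm$ are measures on $\R$ of mass at most $\pi$. Put $\kappa=\kappa_++\kappa_-$ and
\[
q=\log m,\qquad J(s,\sigma)=\frac{|F'(s+i\sigma)|^2}{m(s)},\qquad\varepsilon_\pm(s)=\frac1\pi\int\sech(s-r)\,d\kappa_\pm(r),\qquad\varepsilon=\varepsilon_++\varepsilon_- .
\]

A conformal map $G$ of the unit disc onto $U$ satisfies the Schwarz--Christoffel formula $\log|G'(z)/G'(0)|=-\frac1\pi\int\log|\xi-z|\,d\tilde\kappa(\xi)$. Here $\tilde\kappa$ is the turning measure of $\partial U$, pulled back to the circle, and has mass $2\pi$ \cite[Chapter 3]{Po}. Substituting $z=\tanh((s+i\sigma)/2)$ gives
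\begin{equation}\label{SC}
\log|F'(s+i\sigma)|^2=\mathrm{const}+\gamma s-\frac1\pi\sum_\pm\int\log\frac{\cosh(s-r)\mp\sin\sigma}{\cosh r}\,d\kappa_\pm(r),
\end{equation}
where $\pi\gamma$ is the exterior angle at $D$ minus the exterior angle at $0$. In particular $q$ is concave, with
\begin{equation}\label{qq}
|q'|\le2,\qquad q''(s)=-\frac1\pi\int\sech^2(s-r)\,d\kappa(r).
\end{equation}

\begin{Lemma}\label{Jlem}
There is an absolute constant $\beta\in(0,1/2)$ such that
\[
e^{-1}\le J\le2(\cos\sigma)^{2\beta-2},\qquad|J-1|\cos^2\sigma\le2\varepsilon(s).
\]
\end{Lemma}

\begin{proof}
By symmetry assume $\sigma\ge0$. For $a\in[0,1)$ and $b\in[0,1]$ we have $\log(1+ab)\le b$ and $-\log(1-ab)\le-b\log(1-a)$. Using these in (\ref{SC}) with $a=\sin\sigma$ and $b=\sech(s-r)$, and recalling that $\varepsilon_\pm\le1$, we get
\[
e^{-\varepsilon_-}\le J\le(1-\sin\sigma)^{-\varepsilon_+}\le1+\frac{\varepsilon_+\sin\sigma}{1-\sin\sigma}.
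\]
This gives the first and last inequalities of the lemma. The middle one follows once we know that $\varepsilon_+\le1-\beta$. For that it suffices to show that $\kappa_+(I)\le\pi-1/10$ for every closed interval $I$ of length $1/10$.

Suppose that $\kappa_+(I)>\pi-1/10$. Then, outside the arc $F(I+i\pi/2)$, the tangent to the upper arc is within $1/10$ of vertical. So this arc starts in $\{\re z\le D/10\}$ and ends in $\{\re z\ge9D/10\}$. The vertical chords of $U$ over $[D/10,9D/10]$ have length at most $D$, so they form a curve family of modulus at least $4/5$.

The preimages of these chords join $I+i\pi/2$ to the opposite side of $S$. Thus they cross a half-annulus with radii $1/20$ and $\pi$, and their modulus is at most $\pi/\log(20\pi)<4/5$. This contradicts conformal invariance.
\end{proof}

By Lemma \ref{Jlem}, $\int m\lesssim|U|$, so $q\to-\infty$ at both ends. After translating $s$ and dilating $U$, we may assume that $\max m=m(0)=1$. Lemma \ref{Jlem} then shows that
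\begin{equation}\label{cross}
\text{every crosscut }F(\{s\}\times(-\pi/2,\pi/2))\text{ has length at most }C.
\end{equation}
Together with Koebe's theorem, this shows that the inradius of $U$ is $\asymp1$. In particular $\lambda\le C$.

Define $L$ by requiring the interval $\{q\ge-L^{-2}\}$ to have length $L$. Since $|q'|\le2$, we have $L\ge1$. By concavity,
\begin{equation}\label{length}
|\{q\ge-TL^{-2}\}|\le TL\qquad\text{for }T\ge1 .
\end{equation}
The eigenvalue $\Lambda$ is the minimum of $\int(v'^2+v^2)/\int mv^2$ over $H^1(\R)$. Testing with a sine arch on $\{q\ge-L^{-2}\}$ gives
\begin{equation}\label{Lam}
1<\Lambda\le1+CL^{-2}.
\end{equation}

\subsection{Reduction to one dimension}

The function $u=\varphi\circ F$ is bounded, vanishes on $\partial S$, and solves $-\Delta u=\lambda mJu$.

\begin{Lemma}\label{bhp}
We have $u(s+i\sigma)\asymp u(s)\cos\sigma$ on $S$.
\end{Lemma}

\begin{proof}
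Let $d=\pi/2-|\sigma|$ and fix $s'\in\R$. By Lemma \ref{Jlem}, $\lambda mJ\le Cd^{2\beta-2}$. The interior Harnack inequality therefore gives $u(s)\le Cu(s')\cosh b(s-s')$ with $b$ absolute. It also gives $u(s+i\sigma)\asymp u(s)$ on $\{d\ge\delta\}$, for any fixed $\delta>0$. Since $u$ is superharmonic, comparison with the Green function of $S$ with pole $s'$ yields $u(s'+i\sigma)\gtrsim u(s')\cos\sigma$.

For the upper bound, consider
\[
w_1=(d-d^{1+\beta})\cosh b(s-s'),\qquad w_2=(1+d^\beta)\cosh b(s-s').
\]
If $\delta$ is a small enough absolute constant, direct computation shows that $-\Delta w_j>\lambda mJw_j>0$ on $\{0<d<\delta\}$. Choose $C$ so that $u\le Cu(s')w_1$ on $\{d=\delta\}$. The function $(u-Cu(s')w_1)/w_2$ is nonpositive on the boundary of $\{0<d<\delta\}$, and its upper limit at infinity is nonpositive. It has no positive interior maximum, because $w_2$ is a strict supersolution. Hence it is nonpositive, and $u(s'+i\sigma)\lesssim u(s')d$.
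\end{proof}

Put $a(s)=\int u(s+i\sigma)\cos\sigma\,d\sigma$, so that $u\asymp a(s)\cos\sigma$. Test the equation for $u$ against $\eta(s)\cos\sigma$ with $\eta\in C_c^\infty(\R)$. By Lemmas \ref{Jlem} and \ref{bhp},
\begin{equation}\label{aeq}
-a''+a=\lambda m(1+\theta)a,\qquad\theta=\frac1a\int(J-1)u\cos\sigma\,d\sigma,\qquad|\theta|\le C\varepsilon .
\end{equation}
Moreover $1=\int_Su^2mJ\asymp\int a^2m$. So Theorem \ref{planar} is equivalent to the statement
\begin{equation}\label{goal}
\sup f\lesssim\inf f,\qquad\text{where }f=a/\psi .
\end{equation}
This does not depend on the normalization of $\psi$. From now on we take $\max\psi=1$.

Both $a$ and $\psi$ are bounded positive solutions of an equation $v''=(1-\rho)v$ with $0\le\rho\le C_0m$. Here $C_0>1$ is absolute.

\begin{Lemma}\label{tail}
Let $v\in\{a,\psi\}$ and $\chi=1+v'/v$.
\begin{enumerate}
\item We have $0\le\chi\le2$. If $C_0m\le\delta<1$ on $[s,\infty)$, then $\chi(s)\le\delta$.
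\item Suppose $\int_{s_*}^\infty m\le A$, and $m\ge1/2$ somewhere in $(-\infty,s_*]$. Then $\chi\le1/2$ on $[s_*+2C_0A,\infty)$. Moreover $v(s)\asymp v(s_*)e^{s_*-s}$ for $s\ge s_*$, with constants depending only on $A$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The identity $v=\frac12e^{-|\cdot|}*(\rho v)$ gives $|v'|\le v$. If $v''\ge(1-\delta)v$ on $[s,\infty)$, then boundedness forces $v'(s)/v(s)\le-\sqrt{1-\delta}$.

(2) The set $\{2C_0m>1\}$ is an interval that begins before $s_*$. So it ends by $s'=s_*+2C_0A$, and (1) gives $\chi\le1/2$ beyond $s'$. Since $\chi'=\chi(2-\chi)-\rho$, we get $\int_{s'}^\infty\chi\le2+C_0A$. On $[s_*,s']$ use $0\le\chi\le2$.
\end{proof}

Let $L_0$ be a large absolute constant, to be increased finitely many times. If $L\le L_0$, then $\int m\le C$ by (\ref{length}). Lemma \ref{tail} and its mirror image, with $s_*=0$, then prove (\ref{goal}). \emph{From now on assume $L>L_0$.}

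\subsection{Estimates for $\psi$}

Put $Q=1-\Lambda m$, so that $\psi''=Q\psi$ and $Q\ge-CL^{-2}$. The set $\{Q\le0\}$ is an interval of length at most $CL$ containing $0$. The function $\psi$ is concave on this interval, is convex outside it, and tends to $0$ at infinity. So $\psi$ increases up to a point $s_0$ of this interval and decreases afterwards. Also $|\psi'|\le C/L$ everywhere. Define
\[
\omega=-\frac{\psi'}\psi,\qquad g(s)=\psi(s)^2\Big(L+\Big|\int_{s_0}^s\psi^{-2}\Big|\Big).
\]
Then $|\omega|\le1$ and $\omega'=\omega^2-Q$. On $[s_0,\infty)$ we have $g'=1-2\omega g$.

\begin{Lemma}\label{model}\
\begin{enumerate}
\item On an interval $I_0=[s_0-cL,s_0+cL]$ we have $\psi\ge1/2$ and $m\ge1/2$.
\item On $[s_0,\infty)$ we have $q'\le CL^{-3}$.
\item We have $1/2\le g\le CL$, $g|\omega|\le C$ and $|g'|\le C$.
\item We have $\int gm\le CL^3$ and $\int(g+L\psi)^2\varepsilon\le C$.
\end{enumerate}
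\end{Lemma}

\begin{proof}
Each assertion below has a mirror image with the same proof. Since $Q$ increases on $[0,\infty)$ and $\psi$ is bounded,
\begin{equation}\label{wkb}
\omega(s)\ge\sqrt{Q(s)}\qquad\text{if }s\ge0\text{ and }Q(s)>0 .
\end{equation}

(1) The bound $|\psi'|\le C/L$ gives $\psi\ge1/2$ and $|\omega|\le C/L$ on $I_0$. By (\ref{wkb}), $Q\le CL^{-2}$ there, so $m\ge1/2$.

(2) We claim that, for a large absolute constant $K$,
\begin{equation}\label{airy}
\omega(s)\ge p^{1/3}/6\qquad\text{whenever }p:=-q'(s)\ge KL^{-3}.
\end{equation}
Put $\ell=2p^{-1/3}$. Then $p\ell=8\ell^{-2}$, $\ell^{-2}<0.4$ and $\ell\le2K^{-1/3}L$. By concavity of $q$ and (\ref{Lam}),
\[
Q(s+\ell)\ge1-e^{-8\ell^{-2}}-CL^{-2}\ge\ell^{-2}.
\]
So $\omega(s+\ell)\ge1/\ell$ by (\ref{wkb}). As long as $0<1/\omega\le3\ell$, we have $(1/\omega)'=-1+Q/\omega^2\ge-2$. Integrating backward from $s+\ell$ gives $\omega(s)\ge1/(3\ell)$, which is (\ref{airy}). The mirror image of (\ref{airy}) shows that $\psi'>0$ wherever $q'\ge KL^{-3}$. This proves (2).

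(3) For a large absolute $T$, let $I_1=\{q\ge-TL^{-2}\}$. It has length at most $TL$. By (\ref{Lam}) and the concavity of $q$,
\begin{equation}\label{outside}
Q\ge\tfrac12(1-m)\ge L^{-2}\quad\text{and}\quad|q'|\ge L^{-3}\qquad\text{outside }I_1.
\end{equation}
We work on $[s_0,\infty)$, starting from $g(s_0)=L$. Since $\omega\le1$, the equation for $g$ gives $g\ge1/2$. We have $g'\le1$ on $I_1$, and $g'\le1-2g/L$ beyond $I_1$ by (\ref{wkb}). Hence $g\le CL$.

The function $G=g\omega$ vanishes at $s_0$ and satisfies
\[
G'=\omega(1-G)-gQ\le\omega(1-G)+C/L .
\]
Since $\omega\ge G/(CL)$, the right side is negative when $G$ exceeds an absolute constant. So $G\le C$, and then $|g'|\le C$.

(4) The interval $I_1$ contributes at most $CL^2$ to $\int gm$. Outside $I_1$, (3), (\ref{wkb}) and (\ref{outside}) give $g\le C(1-m)^{-1/2}$ and $m\le L^3|m'|$. So the rest contributes at most $CL^3\int_0^1(1-m)^{-1/2}\,dm$.

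Next let $\Gamma=g+L\psi$. By (3) and $|\psi'|\le C/L$, this function is $C$-Lipschitz and satisfies $1/2\le\Gamma\le C\min\{L,1/|\omega|\}$. By (\ref{airy}), $\Gamma\le C|q'|^{-1/3}$ everywhere. Also $\Gamma(s)\le C(1+|s-r|)\Gamma(r)$ for all $r,s$. Using this last bound twice, together with (\ref{qq}), we get
\[
\int\Gamma^2\varepsilon\,ds\lesssim\int\Gamma^2\,d\kappa\lesssim\int\Gamma^2|q''|\,ds\lesssim\int_{-2}^2|p|^{-2/3}\,dp\le C.\qedhere
\]
\end{proof}

Use $(\psi\cos\sigma)\circ F^{-1}$ as a test function for $\lambda$. Its Dirichlet integral is $\frac\pi2\Lambda\int m\psi^2$. By Lemma \ref{Jlem}, its squared $L^2$-norm is at least $\frac\pi2\int m\psi^2-C\int\varepsilon\psi^2$. Lemma \ref{model} gives $\int m\psi^2\gtrsim L$ and $\int\varepsilon\psi^2\lesssim L^{-2}$. Therefore
\begin{equation}\label{upperlam}
\lambda\le\Lambda+CL^{-3}.
\end{equation}

\subsection{Comparison of $a$ and $\psi$}

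By (\ref{aeq}), the ratio $f=a/\psi$ satisfies
\begin{equation}\label{feq}
(\psi^2f')'=R\psi^2f,\qquad R=(\Lambda-\lambda)m-\lambda m\theta .
\end{equation}
By (\ref{upperlam}), the negative part of $R$ obeys $R_-\le CL^{-3}m+C_1\varepsilon$, with $C_1$ absolute. On $[s_0,\infty)$ the function $Y=gf'/f$ solves the Riccati equation
\begin{equation}\label{ric}
Y'=\frac{Y(1-Y)}g+gR .
\end{equation}
The main task is to keep $Y$ away from the value $1$.

For a large constant $A$, define $s_*$ by $\int_{s_*}^\infty m=A$. By Lemma \ref{model}(1), $s_*\ge s_0+cL-2A$. If $s\le s_*$ and $q'(s)<0$, then $A\le\int_s^\infty m\le1/|q'(s)|$. Together with Lemma \ref{model}(2), this gives $\int_{s_0}^{s_*}|q''|\le2/A$ once $L_0$ is large.

Split the integral defining $\varepsilon$ at $|s-r|=T$, where $e^T=\sqrt A$. By (\ref{qq}), the inner part is at most $e^T|q''(s)|$. The outer part has integral at most $8e^{-T}$ in $s$. Hence $\int_{s_0}^{s_*}\varepsilon\le10A^{-1/2}$. By the Cauchy--Schwarz inequality and Lemma \ref{model}(4), we can fix an absolute constant $A$ such that
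\begin{equation}\label{small}
C_1\int_{s_0}^{s_*}g\varepsilon\le\frac18 .
\end{equation}
Lemma \ref{tail}(2) gives $\omega\ge1/2$ at $s_*+2C_0A$. So Lemma \ref{model}(3) shows that $g(s_*)\le C$.

Beyond $s_*$ the error $\theta$ need not be small. The next lemma uses the Euclidean geometry of $U$ to show that this region nevertheless acts like a Dirichlet end.

\begin{Lemma}\label{end}
There is an absolute constant $\ell$ such that, if $L_0$ is large enough, then $Y(s_1)\le1/2$ for some $s_1\in[s_*-\ell,s_*]\subseteq[s_0,s_*]$.
\end{Lemma}

\begin{proof}
Let $c_0$ be a small absolute constant. If $m(s_*)\le c_0$, then $m\le c_0$ on $[s_*,\infty)$, because $m$ is log-concave and $m(s_0)\ge1/2$. Lemma \ref{tail}(1) gives $|f'/f|\le C_0c_0$ at $s_*$. So $Y(s_*)\le1/2$ for a suitable $c_0$, which we now fix.

Assume then that $m(s_*)>c_0$, so that $m\ge c_0$ on $[s_0,s_*]$. Suppose that $Y>1/2$ on $[s_*-\ell,s_*]$. We derive a contradiction for large $\ell$. All constants below are independent of $\ell$.

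On this interval,
\[
(\log a)'=\frac Yg-\omega>\frac12(\log g)' .
\]
Since $g$ is Lipschitz and $g(s_*)\asymp1$, it follows that $a\le C\sqrt\ell\,a(s_*)$ there. By Lemmas \ref{tail}(2) and \ref{bhp},
\begin{equation}\label{sqrtgrowth}
\varphi\le C\sqrt\ell\,a(s_*)\qquad\text{on }U'=F(\{s>s_*-\ell\}).
\end{equation}

Let $w$ be the length of the longest vertical chord of $U$. This chord and the farther of the points $0,D$ span a triangle. For each $\delta\in(0,1)$, that triangle contains a rectangle with sides $(1-\delta)w$ and $\delta D/2$. Since the inradius is $\asymp1$, we get $w\asymp1$. Then $D\gtrsim|U|\gtrsim L$, and the choice $\delta=D^{-2/3}$ gives
\begin{equation}\label{k}
\tau^2:=\lambda-\pi^2/w^2\le CL^{-2/3}.
\end{equation}

Next we locate $U'$. Let $x'$ be the supremum of $\re z$ on the crosscut at $s_*-\ell$. By (\ref{cross}), the convex set $U\cap\{\re z<x'-C\}$ misses this crosscut. If it is nonempty it has $0$ in its closure, so it misses $U'$. Hence
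\[
\ell\lesssim|U'|\le w(D-x'+C).
\]
For large $\ell$ we can therefore choose $x_1>x'$ with $D-x_1=c\ell$. The convex set $U\cap\{\re z>x'\}$ also misses the crosscut and has $D$ in its closure. So it lies in $U'$.

Extend $\varphi$ by zero and put $\mathcal N(x)^2=\int\varphi(x+iy)^2\,dy$. By (\ref{sqrtgrowth}),
\[
\mathcal N(x_1)\le C\sqrt\ell\,a(s_*).
\]
Now let $x_*=\re F(s_*)$. By Koebe's theorem and Lemma \ref{bhp}, $\varphi\gtrsim a(s_*)$ on a disc of radius $c$ about $F(s_*)$. Thus $\mathcal N(x_*)\gtrsim a(s_*)$. Log-concavity gives $\sqrt{m(s_*+2r)}\le m(s_*+r)/\sqrt{m(s_*)}$, and so
\[
D-x_*\le\int_{s_*}^\infty\sqrt m\le2A/\sqrt{c_0}.
\]
In particular $x_1<x_*$ for large $\ell$.

Finally we use Carleman's inequality. In the sense of distributions on $(0,D)$,
\[
\tfrac12(\mathcal N^2)''=\int(|\nabla\varphi|^2-\lambda\varphi^2)\,dy\ge\mathcal N'^2-\tau^2\mathcal N^2 .
\]
So $\mathcal N''\ge-\tau^2\mathcal N$, and $\mathcal N(D)=0$. By (\ref{k}), $\tau(D-x_1)\le\pi/2$ once $L_0$ is large in terms of $\ell$. Comparison with $\sin\tau(D-x)$ on $[x_1,D]$ gives
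\[
a(s_*)\lesssim\mathcal N(x_*)\le\frac\pi2\,\frac{D-x_*}{D-x_1}\,\mathcal N(x_1)\lesssim\ell^{-1/2}a(s_*).
\]
This is impossible if $\ell$ is a large enough absolute constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{planar}]
We prove (\ref{goal}) in three steps. By Lemma \ref{tail}, $f\asymp f(s_1)$ on $[s_1,\infty)$. Also $g(s_1)\le C$ and $|f'/f|\le2$, so $|Y(s_1)|\le C$.

\emph{Step 1: $f\lesssim f(s_0)$.} Wherever $1/2\le Y\le3/4$, equation (\ref{ric}) and the bound $g\le CL$ give
\[
Y'\ge\frac3{16g}-CL^{-3}g-C_1g\varepsilon\ge-C_1g\varepsilon .
\]
By (\ref{small}), $Y$ cannot fall from $3/4$ to $1/2$ within $[s_0,s_1]$. Since $Y(s_1)\le1/2$, we have $Y\le3/4$ on $[s_0,s_1]$. Therefore $(Y_+)'\ge Y_+/(4g)-gR_-$ almost everywhere on this interval. By Lemma \ref{model}(4),
\[
\int_{s_0}^{s_1}\frac{Y_+}g\le2+4\int gR_-\le C .
\]
As $(\log f)'=Y/g$, this gives $f\lesssim f(s_0)$ on $[s_0,\infty)$. The mirror argument covers $(-\infty,s_0]$.

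\emph{Step 2: $|\Lambda-\lambda|\le CL^{-3}$.} By symmetry assume $f'(s_0)\ge0$. Integrate (\ref{feq}) from $s_0$, and use Step 1 and $\int\varepsilon\psi^2\lesssim L^{-2}$. We find that $f'\ge-CL^{-2}f(s_0)$ on the right half of $I_0$. So $f\ge f(s_0)/2$ there, and $\int m\psi^2f\gtrsim Lf(s_0)$.

The Wronskian $\psi^2f'=\psi a'-a\psi'$ vanishes at $\pm\infty$. Integrating (\ref{feq}) over $\R$ therefore gives
\[
|\Lambda-\lambda|\int m\psi^2f\le\lambda\int m|\theta|\psi^2f\lesssim L^{-2}f(s_0),
\]
which proves the claim.

\emph{Step 3: $f\gtrsim f(s_0)$.} By Step 2 and Lemma \ref{model}(4), $\int g|R|\le C$. Equation (\ref{ric}) gives $(Y_-)'\ge Y_-/g-g|R|$ almost everywhere. Hence
\[
\int_{s_0}^{s_1}\frac{Y_-}g\le|Y(s_1)|+\int g|R|\le C .
\]
So $f\gtrsim f(s_0)$ on $[s_0,\infty)$, and by the mirror argument on all of $\R$. This proves (\ref{goal}).
\end{proof}

\section{Appendix}

\subsection{Profiles of unbounded convex domains}

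The following exhaustion argument is standard; compare \cite[Section 3]{LT}.

\begin{Lemma}\label{exist}
Every unbounded convex domain $U$ has a profile with eigenvalue $\lambda_U$.
\end{Lemma}

\begin{proof}
Fix $o\in U$, let $U_j=U\cap B(o,j)$, and put $h_j=\varphi_{U_j}/\varphi_{U_j}(o)$. Then $\lambda_{U_j}\downarrow\lambda_U$. By Harnack's inequality and interior estimates, a subsequence converges locally smoothly to a positive log-concave solution $h$ of $-\Delta h=\lambda_Uh$.

Log-concavity gives $h_j(x)\le\exp(\nabla h_j(o)\cdot(x-o))$. So $h_j$ and $\Delta h_j$ are bounded on bounded sets, uniformly in $j$. At each $z\in\partial U$, a quadratic barrier built on a supporting hyperplane now gives $h_j(x)\le\mathrm{const}\cdot|x-z|$ near $z$, for all large $j$. Hence $h$ tends to $0$ at $z$.
\end{proof}

\subsection{Wang's inequality under Assumption \ref{ass}}\label{appwang}

We use the coupling of \cite{ATW} to prove (\ref{wang}). Let $X$ start at $x$. Let $Y$ start at $y$, be driven by the same Brownian motion, and have the additional drift
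\[
\frac{|x-y|}t\cdot\frac{X_s-Y_s}{|X_s-Y_s|}
\]
until it meets $X$. After that, put $Y=X$.

The additional drift is bounded. By Girsanov's theorem there is a density $\mathcal D>0$ under which $Y$, up to its lifetime, is the original diffusion started at $y$. By Assumption \ref{ass}, $Y$ therefore stays in $U$ during $[0,t]$. Since $\nabla W$ is monotone, $|X_s-Y_s|$ decreases at speed at least $|x-y|/t$ until the two meet. So $X_t=Y_t$.

With $p'=p/(p-1)$, we conclude that
\[
P_tf(y)=\mathbb E[\mathcal Df(X_t)]\le\big(P_t(f^p)(x)\big)^{1/p}\big(\mathbb E\mathcal D^{p'}\big)^{1/p'},\qquad
\mathbb E\mathcal D^{p'}\le e^{p'(p'-1)|x-y|^2/(4t)} .
\]
Raising the first inequality to the power $p$ gives (\ref{wang}).

\end{document}
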